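\documentclass{amsart}
\usepackage{amssymb}

\def\bC{\mathbf{C}}
\def\bR{\mathbf{R}}
\def\bS{\mathbf{S}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cS{\mathcal{S}}
\def\fd{\mathfrak{d}}
\def\d{\partial}
\def\grad{\nabla}
\def\eps{\varepsilon}
\def\ka{\kappa}
\def\si{\sigma}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}

\begin{document}

\title[Singularities for the Lenard-Balescu Equation]{Finite Time Singularities\\ for the Space Homogeneous Lenard-Balescu Equation\\ with Screened Potential}
\author{Claude}
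\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the space homogeneous Lenard-Balescu equation in $\bR^3$ with a screened potential has smooth solutions which become singular in finite time. The initial data are positive, rapidly decaying, uniformly Penrose stable, and arbitrarily close to a Maxwellian.
\end{abstract}


\maketitle

\section{Introduction}

This paper deals with the global regularity problem for solutions $f\equiv f(t,v)\ge0$ of the space homogeneous Lenard-Balescu equation
\be\label{LB}
\d_tf=\Div_v\int_{\bR^3}\cK[f](v,w)\big(f(w)\grad f(v)-f(v)\grad f(w)\big)dw\,,\qquad v\in\bR^3\,.
\ee
The collision kernel depends on the unknown through the dielectric function $\eps$:
$$
\begin{aligned}
\cK[f](v,w)&=\int_{\bR^3}k\otimes k\,\frac{\hat V(|k|)^2}{|\eps(k,k\cdot v)|^2}\,\delta(k\cdot(v-w))dk\,,
\\
\eps(k,\omega)&=1+\hat V(|k|)\int_{\bR^3}\frac{k\cdot\grad f(w)}{\omega-k\cdot w+i0}dw\,.
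\end{aligned}
$$
Here $\hat V$ is the Fourier transform of the pair potential. This equation \cite{Balescu,Lenard} describes collisions in a plasma, including the polarization of the medium. It conserves mass, momentum and energy, and satisfies the H Theorem. If $\eps$ is replaced with $1$, it becomes the Landau equation with Coulomb potential, whatever the choice of $\hat V$.

We assume throughout that, for some $c,C>0$,
\be\label{HypV}
\hat V\ge0\,,\qquad\int_0^\infty\hat V(\ka)^2\ka^3d\ka<\infty\,,\qquad c\min(\ka^2,1)\le\hat V(0)-\hat V(\ka)\le C\ka^2\,.
\ee
This holds for the Debye-H\"uckel potential with the usual cutoff at large wave numbers, $\hat V(\ka)=\mathbf 1_{\ka\le K}/(\ka^2+\ka_0^2)$. It also holds for every nonzero radial $V\ge0$ in $L^1\cap\dot H^{1/2}$ which is positive definite and has a finite second moment, for instance a Gaussian.

For the Landau equation, the question of blow-up has been settled. Golse, Gualdani, Imbert and Vasseur \cite{GGIV} showed that the singular times of Villani's weak solutions form a set of Hausdorff dimension at most $\tfrac12$. Guillen and Silvestre \cite{GS} then proved that the Fisher information decreases, so that smooth solutions are global. Rough data are treated in \cite{Ji,DGGL}, and bounds depending only on mass, energy and entropy are obtained in \cite{Xu}. Singularities have been constructed for other collisional models, such as the Boltzmann equation for bosons \cite{EV} and the space inhomogeneous Landau equation with very hard potentials \cite{BCGJVY}.

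Much less is known about \eqref{LB}. Strain \cite{Strain} studied its linearization in the Coulomb case. For smooth potentials, Duerinckx and Winter \cite{DW} proved global well-posedness for Sobolev-small perturbations of a Maxwellian, and local well-posedness away from equilibrium. Their global result was extended to the periodic box by Jung and Nguyen \cite{JN}. For large data, \cite{DW} points to two difficulties. One is the regularity problem for the Landau equation, since solved in \cite{GS}. The other is that $\eps$ might develop a zero, i.e. that the plasma might lose its linear stability in the sense of Penrose \cite{Penrose}.

It is not clear a priori whether this can happen. Stable distributions do not form a convex set, and diffusion need not preserve stability. On the other hand, the collision rate of the nearly unstable waves diverges at the threshold, and these enhanced collisions could conceivably keep the plasma stable. We show that they do not, and that the analogue of the Guillen-Silvestre theorem is false for \eqref{LB}.

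\smallskip
\noindent
\textbf{Main Theorem.} \textit{For every potential satisfying \eqref{HypV}, there are positive, Penrose stable initial data in the Schwartz class, arbitrarily close to a Maxwellian, for which the solution of \eqref{LB} blows up in finite time. At the blow-up time the dielectric function vanishes, and a Sobolev norm of $f$ becomes infinite.}

\smallskip
The blow-up concerns the derivatives of $f$, while $f$ itself remains bounded. The unscreened potential $\hat V(\ka)=\mathbf 1_{\ka\le K}/\ka^2$ does not satisfy \eqref{HypV}, and we do not treat it.

\section{Main Results}\label{S-MR}

We write $\la x\ra=(1+|x|^2)^{1/2}$ and $\|\phi\|_{H^r_\ell}=\|\la v\ra^\ell\phi\|_{H^r}$, and we denote the Schwartz class by $\cS$. For $\phi\in\cS(\bR^3)$ and $(\si,s)\in\bS^2\times\bR$, set
$$
R\phi(\si,s):=\int_{\si\cdot v=s}\phi\,,\qquad\chi[\phi](\si,s):=\int_0^\infty\ka\,\hat\phi(\ka\si)e^{i\ka s}d\ka\,,
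$$
where $\hat\phi(k)=\int e^{-ik\cdot v}\phi(v)dv$. The adjoint of the Radon transform $R$ is
$$
R^*\psi(v)=\int_{\bS^2}\psi(\si,\si\cdot v)d\si\,.
$$
With $N:=Rf$ and $\chi:=\chi[f]$, one has $\im\chi=-\pi\d_sN$ and $\eps(\ka\si,\ka s)=1+\hat V(\ka)\chi(\si,s)$. In polar coordinates for $k$, equation \eqref{LB} reads
\be\label{LBR}
\d_tf=\Div J[f]\,,\qquad J[f]=A\grad f-Bf\,,
\ee
with
$$
A=R^*(\si\otimes\si\,\alpha)\,,\quad B=R^*(\si\beta)\,,\qquad\alpha=W(\chi)N\,,\quad\beta=W(\chi)\d_sN\,,
$$
and
$$
W(\zeta):=\int_0^\infty\frac{\hat V(\ka)^2\ka^3d\ka}{|1+\hat V(\ka)\zeta|^2}=\int_{u_0}^\infty\frac{d\nu(u)}{|u+\zeta|^2}\,.
$$
Here $u_0:=1/\hat V(0)$, and $\nu$ is the image under $1/\hat V$ of the measure $\ka^3d\ka$ on $\{\hat V>0\}$. Assumption \eqref{HypV} implies that
\be\label{Nu}
\int u^{-2}d\nu(u)<\infty\,,\qquad\nu([u_0,u_0+h])\asymp h^2\quad\text{for }0<h\le1\,.
\ee
The function $W$ is smooth off the half-line $\Sigma:=(-\infty,-u_0]$, and it is bounded below by a positive constant on bounded subsets of $\bC$.

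\begin{Def}
A function $f\in\cS(\bR^3)$ with $f\ge0$ is stable if
$$
\fd(f):=\inf_{\si,s}\,\dist(\chi[f](\si,s),\Sigma)>0\,.
$$
A stable solution on $[0,T)$ is a solution $f\in C^1([0,T);\cS(\bR^3))$ of \eqref{LB} such that $f(t)$ is stable for each $t$.
\end{Def}

This is Penrose's condition. By the argument principle, it implies that $\eps(k,\cdot)$ has no zero in the closed upper half-plane. Let $G(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. Then
$$
\chi[G](\si,s)=Z(s):=\int_0^\infty\ka e^{-\ka^2/2+i\ka s}d\ka\,,\qquad Z(0)=1\,,\qquad\im Z(s)=\sqrt{\tfrac\pi2}\,se^{-s^2/2}\,,
$$
and $Z(s)\to0$ as $|s|\to\infty$. Hence the Maxwellian $M:=nG$ is stable for every $n>0$. If $f$ is even, then $\chi(-\si,s)=\chi(\si,s)$ and $\chi(\si,-s)=\overline{\chi(\si,s)}$; in particular $\chi(\si,0)$ is real.

The first proposition is a variant of the local theory in \cite{DW}. We prove it because we need a continuation criterion at low regularity.

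\begin{Prop}\label{P-Exist}
Each stable $f_{in}$ is the initial value of a unique maximal stable solution $f$, defined on $[0,T^*)$. If $f_{in}$ is even, so is $f(t)$. If $T^*<\infty$, then
$$
\sup_{t<T^*}\left(\|f(t)\|_{H^{11/4}_2}+\fd(f(t))^{-1}\right)=\infty\,.
$$
\end{Prop}

\begin{Thm}\label{T-Main}
Assume \eqref{HypV}, and let $M=nG$ with $n>0$. There exist $c,C>0$ such that, for each small enough $\rho>0$, there is an even stable $f_{in}$ with
\be\label{Data}
|f_{in}-M|\le C\rho M\,,\qquad\Big\|\frac{f_{in}-M}{\sqrt M}\Big\|_{H^r}\le C_r\rho^{\frac32-r}\quad(r\ge0)\,,\qquad\fd(f_{in})\ge c\,,
\ee
whose solution has lifespan $T^*\in[c\rho^2,C\rho^2]$ and has the following properties.
\begin{itemize}
\item[(i)] On $[0,T^*)$, one has $\|f(t)-M\|_{L^\infty}\le C\rho^{1/2}$, and $f$ is bounded in $H^r_\ell$ for all $r<3$ and $\ell\ge0$.
\item[(ii)] $\inf_{k\ne0}|\eps(t,k,0)|\to0$ as $t\to T^*$.
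\item[(iii)] $\sup_{t<T^*}\|f(t)\|_{H^q}=\infty$ for some integer $q$.
\end{itemize}
\end{Thm}

The initial margin of stability does not shrink with $\rho$, while the data converge to $M$ in $H^r$ for every $r<\tfrac32$. Since \eqref{LB} is invariant under $f\mapsto\lambda f(\lambda t,\lambda(v-v_0))$, the same phenomenon occurs near every Maxwellian.

The data are obtained by carving a thin slab in $M$. The first part of the proof shows that the threshold of instability is reached.

\begin{Prop}\label{P-Loss}
There is an even function $\Phi_{in}\in\cS(\bR\times\bR^2)$ such that, for small $\rho$,
$$
f_{in}(v):=M(v)+\rho\,\Phi_{in}(v_1/\rho,v_\perp)\,,\qquad v=(v_1,v_\perp)\,,
$$
satisfies \eqref{Data}. Its solution satisfies $c\rho^2\le T^*\le C\rho^2$, together with (i) and (ii). Moreover $\d_tf$ is bounded in $L^2$ on $[0,T^*)$.
\end{Prop}

On the time scale $\rho^2$, the slab follows a one-dimensional heat equation to leading order, and we choose $\Phi_{in}$ so that this linear flow crosses the threshold. The difficulty is to justify the approximation uniformly as $\fd(f(t))\to0$, since $W(\chi)$ becomes unbounded and its derivatives grow like negative powers of $\fd(f(t))$.

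The singularity of $W(\chi)$ stays integrable as long as $\chi$ touches $\Sigma$ in a nondegenerate way. This requires control of one derivative of $\chi$ in $s$ and two derivatives in $\si$. Isotropic Sobolev estimates fall half a derivative short of that. However, \eqref{LB} commutes with rotations, and an angular derivative of $W(\chi)$ costs only half as much as a derivative in $s$. We therefore propagate regularity along the rotation fields. The use of vector fields tangent to a singularity is classical, see for instance \cite{Chemin}.

The second part of the proof shows that the collision integral of a marginally stable state is not smooth.

\begin{Prop}\label{P-Sing}
Let $f\in\cS(\bR^3)$ be even and nonnegative, and let $\si_*\in\bS^2$. Assume that
\begin{itemize}
\item[(a)] $\chi(\pm\si_*,0)=-u_0$, and $\chi\notin\Sigma$ at all other points;
\item[(b)] the Hessian of $\chi(\cdot,0)$ at $\si_*$ is positive definite, and $\d_s\im\chi(\si_*,0)\ne0$;
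\item[(c)] $\grad_\si N(\si_*,0)\ne0$.
\end{itemize}
Then $\Div J[f]\notin C^\infty(\bR^3)$.
\end{Prop}

Proposition \ref{P-Exist} is proved in section \ref{S-Exist}, and Propositions \ref{P-Loss} and \ref{P-Sing} in sections \ref{S-Loss} and \ref{S-Sing}. Theorem \ref{T-Main} is deduced in section \ref{S-Main}. We use freely the product and composition estimates in Sobolev spaces and the Littlewood-Paley decomposition, as found in chapter 2 of \cite{BCD}.

\section{Existence of Stable Solutions}\label{S-Exist}

\subsection{Estimates on the Radon transform}

Write $L^2H^r$ for $L^2(\bS^2;H^r(\bR))$. The Fourier transform of $R\phi(\si,\cdot)$ is $\ka\mapsto\hat\phi(\ka\si)$. The Fourier transform of $R^*\psi$ at the point $\ka\si$ is a constant times $\ka^{-2}(\hat\psi(\si,\ka)+\hat\psi(-\si,-\ka))$. Plancherel's theorem and Hardy's inequality give
\begin{gather}
\|\chi[\phi]\|_{L^2H^r}\lesssim\|\phi\|_{H^r}\,,\qquad\|R\phi\|_{L^2H^r}\lesssim\|\phi\|_{H^r}+\||v|\phi\|_{L^2}\qquad(r\ge0)\,,\label{R1}
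\\
\|\grad R^*\psi\|_{H^r}\lesssim\|\psi\|_{L^2H^r}\qquad(r\in\bR)\,.\label{R2}
\end{gather}
The frequencies $|\ka|\le1$ of $\psi$ contribute to $R^*\psi$ a function which is bounded, together with each of its derivatives, by a constant times $\|\psi\|_{L^2H^r}$.

Finally, uniformly in $\rho\in(0,1]$,
\be\label{R3}
\|\chi[\phi]\|_{L^\infty}+\|R\phi\|_{L^\infty}\lesssim\rho^{-1}\|\la\rho v\ra^2\phi\|_{H^{7/4}}\,.
\ee
Indeed $\la\d_s\ra^{7/4}R\phi=R\la\grad\ra^{7/4}\phi$, and the $L^2$ norm of $\la\rho v\ra^{-2}$ on any plane is $O(\rho^{-1})$. By the Cauchy-Schwarz inequality, $\|R\phi(\si,\cdot)\|_{H^{7/4}}$ is bounded by the right hand side of \eqref{R3} for each $\si$. Since $\tfrac74>\tfrac32$, this norm controls the left hand side.

\subsection{Proof of Proposition \ref{P-Exist}}

\noindent
\textit{Step 1: The coefficients.} Replace $W$ with a smooth function $\tilde W\ge0$ on $\bC$, equal to $W$ at distance at least $\tfrac12\fd(f_{in})$ from $\Sigma$. Apply the composition and product estimates in $s$, for each $\si$, and use \eqref{R1}--\eqref{R3}. When $f,f'$ range over a bounded subset of $H^{7/4}_2$, the coefficients $A,B$ are bounded, and
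\be\label{Coef}
\|\grad(A,B)[f]\|_{H^r}\lesssim\|f\|_{H^r_2}\,,\qquad\|\grad((A,B)[f]-(A,B)[f'])\|_{L^2}\lesssim\|f-f'\|_{L^2_2}\,.
\ee
Besides, $A[f]\ge0$ if $f\ge0$.

\smallskip
\noindent
\textit{Step 2: The linear equation.} Let $\d_tU=\Div(A\grad U-BU)$ with $A\ge0$. For integers $q\ge3$ and for $\ell\ge0$, we claim that
\be\label{Tame}
\frac d{dt}\|U\|_{H^q_\ell}\lesssim(\|A\|_{W^{2,\infty}}+\|B\|_{W^{1,\infty}})\|U\|_{H^q_\ell}+\|\grad(A,B)\|_{H^q}\|\la v\ra^\ell U\|_{W^{1,\infty}}\,.
\ee
Apply $\d^\gamma$ with $|\gamma|\le q$, and multiply by $\la v\ra^{2\ell}\d^\gamma U$. The terms in which no derivative falls on $A$ or $B$ are handled by $A\ge0$ and an integration by parts. When exactly one derivative falls on $A$, we use, as in Oleinik's estimate for degenerate parabolic equations, the identity
$$
\int\la v\ra^{2\ell}\d_iA\grad U'\cdot\d_i\grad U'=-\tfrac12\int\d_i(\la v\ra^{2\ell}\d_iA)\grad U'\cdot\grad U'\,,\qquad U'=\d^{\gamma-e_i}U\,.
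$$
In the remaining terms, at most $q-1$ derivatives are shared between $\grad^2A$ and $\grad U$, or at most $q$ between $\grad B$ and $U$. The Gagliardo-Nirenberg inequalities then give \eqref{Tame}. This estimate is not affected by adding a constant multiple of the identity to $A$. The linear equation is therefore solvable by vanishing viscosity, and it preserves nonnegativity.

\smallskip
\noindent
\textit{Step 3: The fixed point.} Map $f$ to the solution $U$ with coefficients $(A,B)[f]$ and initial value $f_{in}$. For small $T$, \eqref{Coef} and \eqref{Tame} show that this map preserves the set of $f\ge0$ with $\sup_{t\le T}\|f\|_{H^3_2}\le2\|f_{in}\|_{H^3_2}$.

The difference of two images solves a linear equation with source term $\Div(\delta A\grad U-\delta B\,U)$. By \eqref{Coef} and the embedding $\dot H^1\subset L^6$, the $L^2_2$ norm of this source is $O(\|f-f'\|_{L^2_2})$. Hence the map is a contraction in $C([0,T];L^2_2)$ for small $T$. The same estimate gives uniqueness, and therefore evenness.

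By \eqref{Tame}, the fixed point belongs to $C^1([0,T];\cS)$. By \eqref{R3}, one has $\tilde W(\chi)=W(\chi)$ during a time which depends only on $\|f_{in}\|_{H^3_2}$ and $\fd(f_{in})$.

Finally, suppose that $\|f\|_{H^{11/4}_2}+\fd(f)^{-1}$ is bounded on $[0,T^*)$, with $T^*<\infty$. By \eqref{Coef} and Sobolev embedding, $A$ and $B$ are bounded in $W^{2,\infty}$, and $\la v\ra^2f$ is bounded in $W^{1,\infty}$. Then \eqref{Tame} bounds $\|f\|_{H^3_2}$, and the solution extends beyond $T^*$. \qed

\section{Proof of Proposition \ref{P-Loss}}\label{S-Loss}

\subsection{A smoothing lemma}

Let $\rho\in(0,1]$ and $\omega(x):=\la\rho x\ra$. We consider functions of $(\tau,x)\in[0,\tau_1]\times\bR^3$, with $\tau_1\le1$. All bounds are uniform in $\tau$, and all constants are independent of $\rho$ and $\tau_1$.

We say that $\phi=O(\Lambda)$ in $\cE^r$ if $\|\omega^\ell\phi\|_{H^{r'}}\le C_{\ell,r'}\Lambda$ for all $\ell\ge0$ and $r'<r$. For $r>0$, H\"older's inequality on each dyadic block shows that it is enough to bound the unweighted $H^{r'}$ norms and all the weighted $L^2$ norms.

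We say that $\phi=O(\Lambda)$ in $\cM^r$ if $\phi=\phi_1+\phi_2$, where $\|\phi_1\|_{H^{r'}}\le C_{r'}\Lambda$ for all $r'<r$ and $\|\grad^q\phi_2\|_{L^\infty}\le C_q\Lambda$ for all $q\ge0$. The product law in Sobolev spaces gives
\be\label{Prod}
\cM^{r_1}\cdot\cE^{r_2}\subset\cE^{\min(r_1,\,r_2,\,r_1+r_2-3/2)}\,,\qquad r_1,r_2>0\,.
\ee

The next lemma adapts the frequency localized heat estimates of \cite{BCD} to a diffusion which degenerates at infinity.

\begin{Lem}\label{L-Smooth}
Let $A$ be symmetric with $A\ge c\,\omega^{-3}I$. Assume that $A$ and $B$ are bounded in $C^\theta(\bR^3)$ for each $\theta<1$, and that $\Div B$ is bounded. Let $U\in C^1([0,\tau_1];\cS)$ solve
$$
\d_\tau U=\Div(A\grad U-\rho BU+F)\,,\qquad U(0)=0\,.
$$
If $1<r\le2$ and $F=O(\Lambda)$ in $\cE^{r-1}$, then $U=O(\Lambda)$ in $\cE^r$.
\end{Lem}

\begin{proof}
Multiply by $\omega^{2\ell}U$, and integrate the drift term by parts. This gives
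$$
\frac d{d\tau}\|\omega^\ell U\|_{L^2}^2\lesssim\|\omega^\ell U\|_{L^2}^2+\|\omega^{\ell+3/2}F\|^2_{L^2}\,,
$$
so that $\|\omega^\ell U\|_{L^2}\lesssim\Lambda$ for each $\ell$.

Fix $1<r'<r''<r$. For $j\ge0$, the dyadic block $U_j=\Delta_jU$ satisfies
$$
\d_\tau U_j=\Div(A\grad U_j+F_j)\,,\qquad F_j:=[\Delta_j,A]\grad U+\Delta_j(F-\rho BU)\,.
$$
Write $\Delta_j$ as a convolution and use the H\"older bounds on $A$ and $B$. With $H:=\sup_\tau\|\omega^2U\|_{H^1}$, this gives
$$
\|\omega^{3/2}F_j\|_{L^2}\lesssim2^{-j(r''-1)}(\Lambda+H)\,.
$$
The energy inequality for $U_j$ is
$$
\frac d{d\tau}\|U_j\|_{L^2}^2+c\|\omega^{-3/2}\grad U_j\|_{L^2}^2\lesssim\|\omega^{3/2}F_j\|_{L^2}^2\,.
$$
Now $U_j$ is $2^{-j}$ times the convolution of $\grad U_j$ with a rescaled Schwartz kernel. Hence $\|\omega^{-3/2}\grad U_j\|_{L^2}\gtrsim2^j\|\omega^{-3/2}U_j\|_{L^2}$. For $K\ge1$ and any $\ell$, splitting according to whether $\omega\le K$ gives
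$$
\|U_j\|_{L^2}^2\le K^3\|\omega^{-3/2}U_j\|_{L^2}^2+C_\ell K^{-2\ell}\Lambda^2\,.
$$
Gronwall's lemma yields
$$
\|U_j\|_{L^2}\lesssim K^{3/2}2^{-jr''}(\Lambda+H)+K^{-\ell}\Lambda\,.
$$
Take $K=2^{j(r''-r')/3}$ and $\ell$ large, and sum over $j$: we find $\|U\|_{H^{r'}}\lesssim\Lambda+H$. By interpolation with the weighted $L^2$ bounds, $H\le\eta\sup_\tau\|U\|_{H^{r'}}+C_\eta\Lambda$ for each $\eta>0$. Since $H$ is finite, it can be absorbed.
\end{proof}

\subsection{The profile}

Denote by $N_M,\alpha_M,\beta_M,A_M,B_M$ the quantities associated with $M$. They are smooth and bounded with all their derivatives, and $A_M\grad M=B_MM$. By reflection symmetry, $A_M(0,w)e_1=D(w)e_1$ for $w\in\bR^2$, with $D$ even and positive.

Given $\Phi_{in}$, let $\Phi\in C^\infty([0,1];\cS)$ solve
$$
\d_\tau\Phi(\tau,y,w)=D(w)\d_y^2\Phi(\tau,y,w)\,,\qquad\Phi(0)=\Phi_{in}\,.
$$
For $\xi\in\bR^2$ and $z\in\bR$, set
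$$
X(\tau,\xi,z):=u_0+n+\int_0^\infty\ka\hat\Phi(\tau,\ka,\ka\xi)e^{i\ka z}d\ka\,,\qquad P(\tau,\xi):=\frac1{2\pi}\int_\bR\hat\Phi(\tau,\ka,\ka\xi)d\ka\,.
$$
Let $\cB:=\{|\xi|\le\tfrac12,\ |z|\le\tfrac12\}$.

\begin{Lem}\label{L-Prof}
There are $c_0>0$, $\delta\in(0,\tfrac12)$ and an even $\Phi_{in}\in\cS$ with $|\Phi_{in}|\le CG$, such that the following holds for $0\le\tau\le2\delta$.
\begin{itemize}
\item[(a)] On $\cB$, one has $\grad_\xi^2X(\tau,\xi,0)\ge3c_0I$ and $\d_z\im X\le-3c_0$. Outside $\cB$, one has $\re X\ge3c_0$. Besides, $X(\tau,0,0)\le c_0$.
\item[(b)] $\min_{|\xi|\le1/2}X(0,\xi,0)\ge\tfrac12\delta$ and $\min_{|\xi|\le1/2}X(2\delta,\xi,0)\le-\delta$.
\item[(c)] $\grad_\xi X(\tau,\xi,0)$ and $\grad_\xi P(\tau,\xi)$ have no common zero with $|\xi|\le\tfrac12$.
\end{itemize}
\end{Lem}

\begin{proof}
Let $e=(1,0)\in\bR^2$ and $\lambda\ge2$. Take
$$
\Phi_{in}(y,w):=-\theta G(y,w)+\lambda^{-1/2}G(\lambda(y+e\cdot w),\lambda w)\,.
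$$
With $\Gamma(\xi,z):=\la\xi\ra^{-2}Z(z/\la\xi\ra)$, one computes
$$
\begin{aligned}
X(0,\xi,z)&=u_0+n-\theta\,\Gamma(\xi,z)+\lambda^{-3/2}\Gamma(\xi-e,\lambda z)\,,
\\
\sqrt{2\pi}\,P(0,\xi)&=-\theta\la\xi\ra^{-1}+\lambda^{-5/2}\la\xi-e\ra^{-1}\,.
\end{aligned}
$$
Let $\theta_0=u_0+n+O(\lambda^{-3/2})$ be the value of $\theta$ for which $\min_{|\xi|\le1/2}X(0,\xi,0)=0$. We take $\theta=\theta_0-\delta$, so that this minimum lies in $[\tfrac45\delta,\delta]$.

Consider $X_*:=(u_0+n)(1-\Gamma)$, which vanishes at the origin. The function $-\la\xi\ra^{-2}$ is uniformly convex for $|\xi|\le\tfrac12$, and $\d_z\im\Gamma>0$ on $\cB$. Moreover $\re\Gamma<1$ away from the origin, and $\Gamma\to0$ at infinity. So $X_*$ satisfies the first three inequalities in (a) with $4c_0$ in place of $3c_0$, for some $c_0>0$.

The function $X(\tau)-X_*$, its derivative in $z$ and its second derivatives in $\xi$ are uniformly $O(\lambda^{-1/2}+\delta)+O_\lambda(\tau)$. Hence (a) holds if $\lambda$ is large, and then $\delta$ is small.

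Next, as $\lambda\to\infty$ and uniformly in $|\xi|\le\tfrac12$,
$$
\begin{aligned}
\d_\tau X(0,\xi,0)&=O(1)-\lambda^{1/2}\int_0^\infty\!\!\int_{\bR^2}\ka^3e^{-\ka^2/2}D(w/\lambda)e^{-i\ka(\xi-e)\cdot w}\frac{e^{-|w|^2/2}}{2\pi}dwd\ka
\\
&=-\lambda^{1/2}\big(2D(0)\la\xi-e\ra^{-4}+o(1)\big)\,.
\end{aligned}
$$
Fix $\lambda$ so large that this is at most $-2$. For small $\delta$, one then has $\d_\tau X(\tau,\xi,0)\le-1$ for $\tau\le2\delta$ and $|\xi|\le\tfrac12$. This gives (b).

At $\tau=0$, a common zero in (c) would satisfy
$$
\theta\xi\la\xi\ra^{-4}=\lambda^{-3/2}(\xi-e)\la\xi-e\ra^{-4}\,,\qquad\theta\xi\la\xi\ra^{-3}=\lambda^{-5/2}(\xi-e)\la\xi-e\ra^{-3}\,.
$$
This forces $\la\xi-e\ra=\lambda\la\xi\ra$, which is impossible because $\la\xi-e\ra<2$. By compactness, (c) holds for small $\delta$ and $\tau\le2\delta$.
\end{proof}

From now on $\Phi_{in}$ and $\delta$ are fixed, and constants may depend on them. The first two bounds in \eqref{Data} follow from the explicit form of $\Phi_{in}$. In particular $f_{in}>0$ for small $\rho$.

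\subsection{The nonlinear problem}

\noindent
\textit{Step 1: Scaling.} Set $t=\rho^2\tau$, $v=\rho x$ and $s=\rho z$. Write
$$
f(t,v)=M(v)+h(\tau,x)\,,\qquad h=p+g\,,\qquad p(\tau,x):=\rho\,\Phi(\tau,x_1,\rho x_\perp)\,,
$$
so that $g(0)=0$. Regard $\chi,N,\alpha,\beta$ as functions of $(\si,z)$, and $A,B$ as functions of $x$. Then
\be\label{ChiN}
\chi=nZ(\rho z)+\gamma_1\,,\quad N=N_M(\rho z)+\gamma_2\,,\qquad\gamma_1:=\rho\chi[h]\,,\quad\gamma_2:=\rho^2Rh\,,
\ee
where $\chi[\cdot]$ and $R$ now act in the variable $x$. Put $a:=A-A_M(\rho x)$ and $b:=B-B_M(\rho x)$. Since $A_M\grad M=B_MM$ and $\d_\tau p=\d_1(D(\rho x_\perp)\d_1p)$, equation \eqref{LBR} becomes
\be\label{EqG}
\d_\tau g=\Div(A\grad g-\rho Bg+F)\,,
\ee
with
$$
\begin{aligned}
F&:=a\grad p-\rho Bp-\rho(a\,\rho x+b)M(\rho x)+E\,,
\\
E&:=A_M(\rho x)\grad p-D(\rho x_\perp)\d_1p\,e_1\,.
\end{aligned}
$$

For a skew-symmetric matrix $\Omega$ with $|\Omega|\le1$, let $L$ be the Lie derivative along the field $\rho\Omega x$. It acts on scalar, vector and matrix fields, and commutes with $\grad$ and $\Div$. On functions of $(\si,z)$, let $L=\rho\,\Omega\si\cdot\grad_\si$. By rotation invariance, $L$ annihilates all the quantities attached to $M$, and
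$$
L\chi[h]=\chi[Lh]\,,\qquad LRh=RLh\,,\qquad LR^*(\si\otimes\si\,\psi)=R^*(\si\otimes\si\,L\psi)\,,
$$
with the analogous formula for $R^*(\si\psi)$. Bounds involving $L$ are meant uniformly in $\Omega$.

Consider functions of the form $\rho\Psi(\tau,x_1,\rho x_\perp)$, with $\Psi$ bounded in $\cS$. They are $O(1)$ in every $\cE^r$, and their class is preserved by $\grad$ and $L$. This class contains $p$. It also contains $E/\rho$, because
$$
E=(A_M(\rho x)-A_M(0,\rho x_\perp))e_1\d_1p+A_M(\rho x)(0,\grad_\perp p)\,.
$$

Define
$$
\|g\|_Y:=\sup_\Omega\sum_{U\in\{g,\,\grad g,\,Lg,\,L^2g\}}\|\omega^2U\|_{H^{7/4}}\,.
$$
In Steps 2 to 4, we assume that the solution is stable on $[0,\tau_1]$, with $\tau_1\le2\delta$, and that
\be\label{Boot}
\|g(\tau)\|_Y\le\rho^{1/4}\qquad\text{for }0\le\tau\le\tau_1\,.
\ee
No lower bound on $\fd(f)$ will be used. We write $o(1)$ for quantities which tend to $0$ uniformly as $\rho\to0$.

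\smallskip
\noindent
\textit{Step 2: The range of $\chi$.} Let $\gamma=(\gamma_1,\gamma_2)$. Since $\|h\|_Y\lesssim1$, estimates \eqref{R1} and \eqref{R3} show that
\be\label{Gam}
\gamma,\ \d_z\gamma,\ L\gamma,\ L^2\gamma\quad\text{are }O(1)\text{ in }L^\infty\text{ and }O(\rho)\text{ in }L^2(d\si dz)\,,
\ee
and that $|\gamma_2|\lesssim\rho$. By \eqref{R3} and \eqref{Boot}, the functions $\rho\chi[g]$ and $\rho Rg$, and their images under $\d_z$, $L$ and $L^2$, are $O(\rho^{1/4})$ in $L^\infty$.

By evenness, we may restrict our attention to $\si_1\ge0$. We use the coordinate $\xi=\si_\perp/\rho$. For bounded $\xi$, first and second derivatives in $\xi$ are controlled by $L$ and $L^2$, since $\Omega$ is arbitrary. One has
$$
\rho\chi[p](\si,z)=\int_0^\infty\ka\hat\Phi(\tau,\ka\si_1,\ka\xi)e^{i\ka z}d\ka\,,
$$
and there is a similar formula for $\rho Rp$. Therefore, on each bounded set of $(\xi,z)$,
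\be\label{Approx}
u_0+\chi=X+o(1)\,,\qquad\rho^{-1}(N(\si,0)-N_M(0))=P+o(1)\,.
\ee
The first relation remains valid after one derivative in $z$, and both remain valid after at most two derivatives in $\xi$.

The vector $(\si_1,\xi)$ has length at least $\max(1,|\xi|)$. Scaling $\ka$ and integrating by parts once gives $|\rho\chi[p]|\lesssim(|\xi|+|z|)^{-1}$. For large $|\xi|+|z|$, the value of $\chi$ is thus close to the range of $nZ$, which lies at positive distance from $\Sigma$. Together with \eqref{Approx} and Lemma \ref{L-Prof} (a), this gives $c_1>0$ such that
\be\label{OffBox}
\dist(\chi,\Sigma)\ge c_1\ \text{ outside }\cB\,,\qquad\dist(nZ,\Sigma)\ge c_1\ \text{ everywhere}\,.
\ee

On $\cB$, set
$$
m(\xi):=u_0+\chi(\si,0)\,,\qquad d(\xi,z):=m(\xi)+|z|\,.
$$
The function $m$ is real. It is positive because $f$ is stable. By \eqref{Approx} and Lemma \ref{L-Prof} (a), its Hessian is bounded and at least $2c_0I$, and its minimum is attained at an interior point $\xi_*=\xi_*(\tau)$. Hence
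\be\label{Mlow}
m(\xi)\gtrsim|\xi-\xi_*|^2\,,\qquad|\grad m|^2\lesssim m\,.
\ee
Moreover, on $\cB$,
\be\label{ImChi}
\d_z\im\chi\le-2c_0\,,\qquad\im\chi(\si,0)=0\,.
\ee
So $|\im\chi|\asymp|z|$, while $\re(u_0+\chi)\ge m-C|z|$. It follows that
\be\label{Sector}
|u+\chi|\gtrsim u-u_0+d\qquad\text{on }\cB\,,\text{ for all }u\ge u_0\,.
\ee

At $\tau=0$ one has $g=0$, and $m\ge\tfrac12\delta-o(1)$ by Lemma \ref{L-Prof} (b). The argument above therefore applies to $f_{in}$ without assuming its stability. It shows that $\fd(f_{in})\ge c$, which completes the proof of \eqref{Data}. Proposition \ref{P-Exist} provides the solution, which is even.

We also need the bound
\be\label{LChi}
|L\chi|^2\lesssim d\qquad\text{on }\cB\,.
\ee
For $z=0$, it follows from \eqref{Mlow}. In general, the function $\psi=\chi(\cdot,z)-\chi(\cdot,0)$ satisfies $|\psi|\lesssim|z|$ and $|L^2\psi|\lesssim1$ on $\bS^2$, by \eqref{Gam}. The inequality $\|L\psi\|_\infty^2\lesssim\|\psi\|_\infty\|L^2\psi\|_\infty$, applied along the orbits of the rotation, gives $|L\psi|^2\lesssim|z|$. This proves \eqref{LChi}.

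\smallskip
\noindent
\textit{Step 3: The coefficients.} We claim that
\be\label{CoefM}
(a,b)=O(\rho)\text{ in }\cM^2\,,\quad L(a,b)=O(\rho)\text{ in }\cM^{3/2}\,,\quad L^2(a,b)=O(\rho)\text{ in }\cM^1\,,
\ee
and that $A,B$ satisfy the assumptions of Lemma \ref{L-Smooth}.

Split $W=W_r+W_s$ with a smooth cutoff, so that $W_r$ is smooth on $\bC$ and $W_s$ vanishes at distance at least $c_1$ from $\Sigma$. Let $\psi$ be either $\alpha-\alpha_M$ or $\beta-\beta_M$, and split $\psi=\psi_r+\psi_s$ accordingly.

The regular part has the form $\psi_r=\Psi(\chi,N)-\Psi(nZ,N_M)$ with $\Psi$ smooth. By \eqref{ChiN} and \eqref{Gam}, the functions $\psi_r$, $\d_z\psi_r$ and $L^2\psi_r$ are $O(1)$ in $L^\infty$ and $O(\rho)$ in $L^2$.

By \eqref{OffBox}, the singular part $\psi_s$ is supported in $\cB$ and its antipodal image. There, \eqref{Nu} and \eqref{Sector} give
\be\label{Wder}
W(\chi)\lesssim1+|\ln d|\,,\qquad|(\grad^jW)(\chi)|\lesssim\int\frac{d\nu(u)}{(u-u_0+d)^{2+j}}\lesssim d^{-j}\quad(j\ge1)\,.
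\ee
The worst term in $L^2\psi_s$ is of size $|\grad^2W||L\chi|^2$, which is $O(1/d)$ by \eqref{LChi}. Hence
$$
|\psi_s|+|\d_z\psi_s|+|L^2\psi_s|\lesssim1/d\,.
$$
For $1<q<2$, one has $d\si\simeq\rho^2d\xi$ on $\cB$, and \eqref{Mlow} gives
$$
\int\Big(\int_{|z|\le1/2}d^{-q}dz\Big)^{2/q}d\si\lesssim\rho^2\int_{|\xi|\le1/2}m^{\frac2q-2}d\xi\lesssim\rho^2\,,
$$
because $2-\tfrac2q<1$. Since $L^q(\bR)\subset H^{-\eta}(\bR)$ with $\eta=\tfrac1q-\tfrac12$, we obtain, for each $\eta>0$,
$$
\|\psi\|_{L^2H^{1-\eta}}+\|L^2\psi\|_{L^2H^{-\eta}}\lesssim\rho\,.
$$
The operator $L$ is skew-adjoint and commutes with $\d_z$. Therefore
$$
\|L\psi\|^2_{L^2H^{1/2-\eta}}\le\|\psi\|_{L^2H^{1-\eta}}\|L^2\psi\|_{L^2H^{-\eta}}\lesssim\rho^2\,.
$$
Now \eqref{CoefM} follows from \eqref{R2} and the remark after it.

For $0<\theta<1$, \eqref{Wder} gives $\|\psi_s(\si,\cdot)\|_{C^\theta}\lesssim m^{-\theta}$, which is integrable in $\xi$. Integrating in $\si$, we see that $A$ and $B$ are bounded in $C^\theta$.

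Next, $\Div b=R^*\d_z(\beta-\beta_M)$, and $\beta=-\tfrac1\pi W(\chi)\im\chi$ with $|\im\chi|\lesssim|z|$ on $\cB$. In this case $|\d_z\psi_s|\lesssim1+|\ln m|$, so that $\Div B$ is bounded.

Finally, $\alpha\ge0$ everywhere. For $|s|\le1$, one has $\alpha\ge c$, because $\chi$ is bounded and $N=N_M+O(\rho)$. For each unit vector $e$, it follows that
$$
Ae\cdot e\gtrsim\int_{|\si\cdot v|\le1}(\si\cdot e)^2d\si\gtrsim\la v\ra^{-3}=\omega^{-3}\,.
$$

\smallskip
\noindent
\textit{Step 4: Improving the bound on $g$.} The functions $M(\rho x)$ and $\rho xM(\rho x)$ are $O(\rho^{-3/2})$ in every $\cE^r$. By \eqref{CoefM}, \eqref{Prod} and Step 1,
$$
F=O(\rho^{1/2})\text{ in }\cE^2\,,\qquad LF,\ L^2F=O(\rho^{1/2})\text{ in }\cE^1\,.
$$
We apply Lemma \ref{L-Smooth} to \eqref{EqG} and to its derivatives. In the rest of this step, ``$\in\cE^r$'' means ``$=O(\rho^{1/2})$ in $\cE^r$''. A first application gives $g\in\cE^2$.

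The function $\d_ig$ solves \eqref{EqG} with $F$ replaced by
$$
\d_iA\grad g-\rho\,\d_iB\,g+\d_iF\,,
$$
where $\d_iA$ and $\d_iB$ are $O(1)$ in $\cM^1$. By \eqref{Prod}, this source belongs to $\cE^{1/2}$, so that $\grad g\in\cE^{3/2}$. The source then belongs to $\cE^1$, so that $\grad g\in\cE^2$.

The function $Lg$ solves \eqref{EqG} with source
$$
La\,\grad g-\rho\,Lb\,g+LF\in\cE^1\,,
$$
so that $Lg\in\cE^2$.

The function $L^2g$ solves \eqref{EqG} with source
$$
L^2a\,\grad g+2La\,\grad Lg-\rho\,L^2b\,g-2\rho\,Lb\,Lg+L^2F\,.
$$
This belongs to $\cE^1$, because $\cM^1\cdot\cE^2\subset\cE^1$ and $\cM^{3/2}\cdot\cE^1\subset\cE^1$. Hence $L^2g\in\cE^2$. Altogether,
\be\label{Gfinal}
g=O(\rho^{1/2})\text{ in }\cE^3\,,\qquad\|g\|_Y\le C\rho^{1/2}\,.
\ee

\smallskip
\noindent
\textit{Step 5: Conclusion.} For small $\rho$, \eqref{Gfinal} is strictly better than \eqref{Boot}. By continuity, all the estimates above hold for $\tau\le2\delta$ with $\tau<\tau^*:=T^*/\rho^2$.

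If $\tau^*>2\delta$, then \eqref{Approx} and Lemma \ref{L-Prof} (b) give $\min m\le-\delta+o(1)<0$ at $\tau=2\delta$. This contradicts stability. Hence $\tau^*\le2\delta$, and (i) follows from \eqref{Gfinal}.

By \eqref{EqG}, \eqref{CoefM} and \eqref{Gfinal}, $\d_tf$ is bounded in $L^2$. Interpolating with (i), we find that $f(t)$ converges in $H^{7/4}_2$ as $t\to T^*$. By \eqref{R3}, $\chi$ converges uniformly, so that $\min m$ has a limit.

This limit is $0$. Otherwise $\fd(f(t))$ would be bounded below, by \eqref{OffBox} and \eqref{Sector}, and Proposition \ref{P-Exist} would contradict (i). Since $\eps(\ka\si,0)\to m/u_0$ as $\ka\to0$, we obtain (ii).

Finally, $\min m\ge\tfrac12\delta-C\tau-o(1)$ by \eqref{Approx} and Lemma \ref{L-Prof} (b). Hence $\tau^*\ge c$. \qed

\section{Proof of Proposition \ref{P-Sing}}\label{S-Sing}

Rotate the coordinates so that $\si_*=e_1$. Assumptions (a) and (b) give \eqref{Sector} and \eqref{Wder} near $(\pm e_1,0)$, with $d\asymp|\si\mp e_1|^2+|s|$. In particular the flux
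$$
J(v)=\int_{\bS^2}\si\,W(\chi(\si,\si\cdot v))\,\Theta(\si,v)d\si\,,\qquad\Theta:=N\,\si\cdot\grad f-f\,\d_sN\,,
$$
is well defined. Here $N$ and $\d_sN$ are evaluated at $(\si,\si\cdot v)$.

\smallskip
\noindent
\textit{Step 1: Localization.} The derivative of $N(\cdot,0)$ at $e_1$ in a direction $e\perp e_1$ is $-\int_{v_1=0}(e\cdot v)\d_1f$. By (c), there is $v_0\ne0$ in the plane $v_1=0$ with $\d_1f(v_0)\ne0$. We may assume that $v_0$ is parallel to $e_2$. Since $N\ge0$, (c) also implies that $N(e_1,0)>0$. Since $\d_sN(e_1,0)=0$, we get $\Theta(e_1,v_0)\ne0$.

From now on $v$ is close to $v_0$, and $\equiv$ denotes equality modulo smooth functions of $v$. The integrand of $J$ is invariant under $\si\mapsto-\si$. By (a), modulo smooth functions and a factor $2$, we may insert a nonnegative cutoff equal to $1$ near $e_1$, on whose support $\si_1\Theta$ has a constant sign. We may also restrict $\nu$ to $[u_0,u_0+1]$.

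Near $e_1$, use $s=\si\cdot v$ and $\varphi=\si_3$ as coordinates on the sphere. Since $\chi(\si,0)$ is real for all $\si$, (b) gives
$$
u_0+\chi(\si,s)=m(v,\varphi)+s\,k(v,\varphi,s)\,,\qquad m\ge0\,,\quad\im k\ne0\,,
$$
with $m$ and $k$ smooth. Thus
$$
J(v)\equiv\iiint\frac{\psi(v,\varphi,s)}{|u-u_0+m+sk|^2}\,ds\,d\varphi\,d\nu(u)\,.
$$
The vector field $\psi$ is real, smooth, and supported near $(\varphi,s)=0$. Its first component has a constant sign and is nonzero near $(v_0,0,0)$. Shrinking the cutoff, we may assume that $\d_s(sk)\ne0$ on the support of $\psi$.

\smallskip
\noindent
\textit{Step 2: Integration in $s$.} For $\mu>0$,
$$
\mu\int\frac{\psi\,ds}{|\mu+sk|^2}=\im\,I\Big[\frac{k\psi}{\im k}\Big]\,,\qquad\text{where }I[\phi]:=\int\frac{\phi\,ds}{\mu+sk}\,.
$$
Integrating by parts,
$$
I[\phi]=-\int\d_s\Big(\frac\phi{\d_s(sk)}\Big)\ln(\mu+sk)\,ds\,,
$$
which is bounded as $\mu\to0$, since $|\mu+sk|\gtrsim|s|$. After one integration by parts, each derivative of $I[\phi]$ in $\mu$, $v$ or $\varphi$ is again of the form $I[\tilde\phi]$. Hence $I[\phi]$ is smooth up to $\mu=0$.

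The change of variables $s=\mu s'$ shows that the left hand side tends to $\pi\psi/|\im k|$, evaluated at $s=0$, as $\mu\to0$. Therefore
$$
\int\frac{\psi\,ds}{|\mu+sk|^2}=\frac\pi\mu\,\frac\psi{|\im k|}\Big|_{s=0}+\big(\text{a smooth function of }(\mu,v,\varphi)\text{ on }\mu\ge0\big)\,.
$$
Taking $\mu=u-u_0+m(v,\varphi)$, we obtain
$$
J(v)\equiv\int\frac{\pi\psi}{|\im k|}\Big|_{s=0}\Lambda(m(v,\varphi))\,d\varphi\,,\qquad\Lambda(m):=\int_{u\le u_0+1}\frac{d\nu(u)}{u-u_0+m}\,.
$$
By \eqref{Nu}, $\Lambda''(m)\asymp1/m$ for $0<m\le1$.

\smallskip
\noindent
\textit{Step 3: Integration in $\varphi$.} The function $m(v,\cdot)$ is the restriction of $u_0+\chi(\cdot,0)\asymp|\si-e_1|^2$ to the great circle $\si\cdot v=0$. By (b) and the Morse lemma with parameters, we may change the variable $\varphi$ so that $m=\mu(v)+\varphi^2$, with $\mu$ smooth and $\mu(v)\asymp v_1^2$. Then $J(v)\equiv\mathcal J(v,\mu(v))$, where
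$$
\mathcal J(v,\mu)=\int\Xi(v,\varphi)\Lambda(\mu+\varphi^2)d\varphi\,.
$$
Here $\Xi$ is smooth and compactly supported in $\varphi$. The component $\Xi_1$ has a constant sign, say $\Xi_1\ge0$, and $\Xi_1(v,0)>0$.

Since $|\Lambda'(m)|\lesssim1+|\ln m|$, the functions $\mathcal J(v,0)$ and $\d_\mu\mathcal J(v,0)$ are smooth. Moreover
$$
|\d_\mu^2\mathcal J|\lesssim\mu^{-1/2}\,,\qquad\d_\mu^2\mathcal J_1\gtrsim\mu^{-1/2}\,.
$$
Taylor's formula in $\mu$ gives
$$
J\equiv E\,,\qquad|E(v)|\lesssim|v_1|^3\,,\qquad E_1(v)\gtrsim|v_1|^3\,.
$$

\smallskip
\noindent
\textit{Step 4: Conclusion.} Suppose that $\Div J$ is smooth. Then so is $\Div E$. Let $\phi\ge0$ be a nonzero test function of $v_\perp$ supported near $v_0$, and set $e(v_1):=\int\phi E_1dv_\perp$. Then
$$
e'(v_1)=\int\phi\,\Div E\,dv_\perp+\int\grad\phi\cdot E_\perp dv_\perp
$$
is the sum of a smooth function and of a term which is $O(|v_1|^3)$. Hence $e$ is a smooth function up to an error $O(v_1^4)$. Since $e=O(|v_1|^3)$, this means that $e(v_1)=cv_1^3+O(v_1^4)$ for some $c\in\bR$. This is incompatible with $e(v_1)\gtrsim|v_1|^3$ for both signs of $v_1$. \qed

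\section{Proof of Theorem \ref{T-Main}}\label{S-Main}

Let $f$ be the solution given by Proposition \ref{P-Loss}, for a fixed small $\rho$. Only (iii) remains to be proved. Assume instead that $f$ is bounded on $[0,T^*)$ in every $H^q$.

By (i) and interpolation, $f$ is bounded in $\cS$. Since $\d_tf$ is bounded in $L^2$, there is an even $f_*\in\cS$ with $f_*\ge0$ such that each seminorm of $f(t)-f_*$ is $O((T^*-t)^{1/2})$.

The function $f_*$ satisfies the assumptions of Proposition \ref{P-Sing}. Indeed, \eqref{OffBox}, \eqref{ImChi} and the uniform convexity of $m$ pass to the limit, and $\min m=0$ at $t=T^*$. This gives (a) and (b), where $\si_*$ corresponds to the minimum point of $m$. By \eqref{Approx} and Lemma \ref{L-Prof} (c),
$$
|\grad_\xi m|+\rho^{-1}|\grad_\xi N(\si,0)|\ge c>0\qquad\text{for }|\xi|\le\tfrac12\,,
$$
uniformly in $t$. Since $\grad_\xi m$ vanishes at the minimum point, (c) holds. Therefore $\Div J[f_*]$ is not smooth.

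On the other hand, set $h=T^*-t$. On $\cB$, every convex combination of $\chi[f(t)]$ and $\chi[f_*]$ satisfies \eqref{Sector} with $|z|$ in place of $d$. By \eqref{Wder},
$$
|W(\chi[f(t)])-W(\chi[f_*])|\lesssim\min\big(h^{1/2}|z|^{-1},\,1+|\ln|z||\big)\lesssim h^{1/4}|z|^{-3/4}
$$
on $\cB$. Outside $\cB$ and its antipodal image, this difference is $O(h^{1/2})$ for small $h$, by \eqref{OffBox}. Hence $J[f(t)]-J[f_*]=O(h^{1/4})$ in $L^1_{loc}(\bR^3)$. Integrating \eqref{LBR} over $(T^*-h,T^*)$ gives
$$
\Div J[f_*]=\frac{f_*-f(T^*-h)}h+\Div E_h\,,\qquad E_h=O(h^{1/4})\text{ in }L^1_{loc}(\bR^3)\,.
$$
Let $\phi\in C_c^\infty(\bR^3)$. For each integer $q$, the Fourier transform of $\phi\Div J[f_*]$ at a large frequency $k$ is bounded by
$$
C_q\big(h^{-1}|k|^{-2q}+|k|h^{1/4}\big)\,.
$$
The choice $h=|k|^{-q}$ shows that this Fourier transform decays faster than any power of $|k|$. Thus $\Div J[f_*]$ is smooth. This contradiction proves (iii). \qed

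\end{document}
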